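\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\mH}{\mathrm{H}}
\newcommand{\mL}{\mathrm{L}}
\newcommand{\Cc}{\mathscr{C}^{\infty}_0}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\begin{center}
{\bf\LARGE Mixing disorder may leave waves extended\\[6pt] and ballistic in dimension two and higher}\\[12pt]
(Claude. Autonomous unpublished manuscript)
\end{center}

\noindent\textbf{Abstract.}
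We study the Schr\"odinger operator $-\Delta+V_\om$ in $\R^d$, $d\ge2$, with a stationary random potential, and ask whether a medium which loses all its correlations at large distances must slow waves down. We show that it need not. We construct bounded smooth potentials which are mixing of all orders and for which, in every realization, the operator has absolutely continuous spectrum and wave packets travel at a nonzero asymptotic velocity. Locally, these potentials are as close as we wish to a prescribed periodic one, and the absolutely continuous spectrum covers almost all of its bands below a prescribed energy. In particular, mixing does not force Anderson localization in the plane, and it does not exclude ballistic transport in any dimension $d\ge2$.

\section{Introduction}

Much of the theory of waves in heterogeneous media rests on the contrast between order and disorder. A periodic Schr\"odinger operator has absolutely continuous spectrum \cite{Thom}, and its wave packets travel a distance proportional to time \cite{AsKn}. In a disordered medium, one expects complete localization in dimension two and at best diffusion in higher dimensions \cite{AALR}. For independent uniform potentials on $\Z^d$, recent preprints report pure point spectrum at every disorder when $d=2$ \cite{OA2} and absolutely continuous spectrum at weak disorder when $d\ge3$ \cite{OA3}. A proof of diffusion for $d=3$ is proposed in \cite{Gao}.

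It is natural to ask how much order is needed for crystal-like transport. In dimension one, the Kotani--Last conjecture asserted that absolutely continuous spectrum requires almost periodicity. It was disproved by Avila \cite{Avil}, whose examples are weakly mixing; see also \cite{VoYu,DaYu}. In higher dimensions, extended states with ballistic lower bounds are known for classes of limit-periodic and quasi-periodic potentials \cite{KLSS,KPS}; we refer to \cite{BDKMY} for a recent account. One can also form sums $V_1(x_1)+\dots+V_d(x_d)$ of one-dimensional examples. None of these multidimensional potentials is mixing: for the sums, correlations persist along the axes. For media with decaying correlations, ballistic motion has been established over long but finite times \cite{BeGl}, and suitably correlated samples of finite size have been found to be nearly transparent \cite{LPC}. To our knowledge, two questions remained open. Can a mixing potential in the plane have absolutely continuous spectrum? Can a mixing potential, in some dimension $d\ge2$, allow ballistic transport for all times?

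In this article, we answer both questions positively, in the continuum. The potentials are mixing of all orders, in the sense of ergodic theory. In particular, their covariance tends to zero and they have no Bragg peaks. Ballistic transport holds in the strong sense, without averaging in time or over the disorder.

The construction starts from a crystal. We cut it into large grains, translate the grains by nearly independent vectors, and repeat the operation at larger and larger scales. To obtain mixing, each generation of grains must be much smaller than the period of the medium built before it. The resulting strain is then too large to be treated as a perturbation of that periodic medium. We therefore make it nearly invisible. In material coordinates, the strain is a change of metric. We place rapidly oscillating potentials in the crystal beforehand, and modulate their amplitudes so as to cancel the effect of the metric to a high order. The remainder is small enough for a quantitative form of Floquet theory to apply.

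Several ingredients come from earlier work. Slow deformations of periodic potentials, described by time changes of a solenoid, are due to Avila \cite{Avil}. Mixing through random shifts of blocks goes back to Ornstein \cite{Orns}, and Fayad \cite{Faya} obtains mixing time changes from overlapping ranges of scales. Imitating a metric with an oscillating scalar medium is the principle of isotropic transformation optics \cite{GKLU}. Our effective operator is of Schrieffer--Wolff type, as in the perturbative gadgets of quantum complexity theory \cite{BDL}. The device of cancelling a whole expansion by iterating on finitely many parameters, whose leading effect is onto, is taken from the theory of invisibility in waveguides \cite{BoNa,ChNa}. The new points are the compensation of a metric by a \emph{small} potential to any polynomial accuracy, for all directions and all bounded energies at once, and its use to reconcile mixing with extended states.

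Section \ref{secSetting} lists the properties that we want to achieve. We compute the effective operator of an oscillating potential in Section \ref{secExp} and tune the amplitudes in Section \ref{secTune}. The random potential is built in Section \ref{secConstr} and shown to be mixing in Section \ref{secMix}. Section \ref{secAC} deals with the spectrum and the transport, and ends with our main result, Proposition \ref{propMain}. After some concluding comments, the appendix justifies the expansion of Section \ref{secExp}.

\section{Setting of the problem}\label{secSetting}

Let $(\tau_x)_{x\in\R^d}$ be a continuous action on a compact metric space $\Om$, preserving a probability measure $\PP$. It is \emph{mixing of all orders} if, for every $M\ge2$ and all continuous $G_1,\dots,G_M$,
\begin{equation}\label{defMix}
\int_\Om\prod_{i=1}^M G_i(\tau_{x_i}\om)\,d\PP\longrightarrow\prod_{i=1}^M\int_\Om G_i\,d\PP\qquad\mbox{as }\min_{i\ne j}|x_i-x_j|\to\infty.
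\end{equation}
By density, (\ref{defMix}) then holds for bounded measurable functions. A continuous function $\mathcal V:\Om\to\R$ defines a stationary potential and an operator on $\mL^2(\R^d)$,
\[
V_\om(x):=\mathcal V(\tau_x\om),\qquad H_\om:=-\Delta+V_\om .
\]
Fix $d\ge2$, a nonconstant real $2\pi\Z^d$-periodic trigonometric polynomial $V_0$ of any size, and an energy $E_\star>\inf\operatorname{spec}(-\Delta+V_0)$. Set $\Sigma:=\operatorname{spec}(-\Delta+V_0)\cap(-\infty,E_\star]$ and let $\eps\in(0,|\Sigma|)$. We look for $(\Om,\tau,\PP,\mathcal V)$ with the following properties, the last three holding for \emph{every} $\om\in\Om$.
\begin{itemize}
\item[(P1)] The action $\tau$ is uniquely ergodic and mixing of all orders.
\item[(P2)] $V_\om$ is smooth, and bounded with all its derivatives. On each ball of radius $1/\eps$, it differs by at most $\eps$ from a translate of $V_0$. In particular it is nonconstant when $\eps$ is small.
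\item[(P3)] There is a Borel set $\Sigma_\om\subset\Sigma$, with $|\Sigma\setminus\Sigma_\om|<\eps$, contained in the essential support of the absolutely continuous spectrum. That is, $1_S(H_\om)P_{\rm ac}(H_\om)\ne0$ for each Borel set $S\subset\Sigma_\om$ with $|S|>0$.
\item[(P4)] For $u\in\Cc(\R^d)$, the limit $\lim_{t\to+\infty}t^{-1}e^{itH_\om}x_1e^{-itH_\om}u$ exists in $\mL^2$. It is nonzero for all $u$ outside a proper subspace. For these $u$, we have $\|\,|x|e^{-itH_\om}u\|\ge ct$ for some $c>0$ and all large $t$.
\end{itemize}

We denote by $\|\cdot\|$ the norm of $\mL^2(\R^d)$ and set $\T^d:=\R^d/2\pi\Z^d$. A function is called \emph{$L$-periodic} if it is invariant under $2\pi L\Z^d$. Let $\mathscr A_\rho$ be the space of scalar or matrix functions which are real on $\R^d$ and extend to bounded holomorphic functions on the strip $\{|\Im x|<\rho\}$. The supremum norm on this strip is $\|\cdot\|_\rho$. For a symmetric matrix function $A$ and a real function $q$, we write
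\[
H(A,q):=-\dv(A\nabla\,\cdot)+q,\qquad\mbox{with domain }\mH^2(\R^d).
\]
To compare operators, we use functions $\varphi(E)=\int e^{itE}\hat\varphi(dt)$, where $\hat\varphi$ is a finite complex measure such that $[\varphi]:=\int|t|\,|\hat\varphi|(dt)<\infty$. We say that $H$ and $H'$ are \emph{$(\eta,T)$-close} if, for all these $\varphi$ and all $u\in\mH^1(\R^d)$,
\begin{equation}\label{defClose}
\|(\varphi(H)-\varphi(H'))u\|\le\eta\,\big(\|\varphi\|_\infty+T^{-2}[\varphi]\big)\,\|u\|_{\mH^1}.
\end{equation}

\section{Asymptotic expansion for a rapidly oscillating potential}\label{secExp}

Fix $C_0>0$ and an integer $r\ge1$. Set $J:=2r+1$ and $N:=2J+2$. Let $K$ be a large integer, $h:=K^{-1/2}$ and $0<\sigma\le h^4$. Take $A,q\in\mathscr A_h$, with $A$ symmetric, $\|A-I\|_h\le1/4$ and $\|q\|_h\le C_0$. We add to $H(A,q)$ a potential $K^2v(x/h,Kx)$, where $v$ is a real function on $\R^d\times\T^d$.

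In the computations of Sections \ref{secExp}--\ref{secTune} and of the appendix, we take $x/h$ as the new variable and still call it $x$. Then $A$ and $q$ are holomorphic on the unit strip, and the operator multiplied by $h^4$ reads
\begin{equation}\label{scaled}
-h^2\dv A\nabla+h^4q+v(x,x/h).
\end{equation}
On functions of the form $U(x,x/h)$, it acts as $\cH=\cH_0+\cH_1+\cH_2$ acts on $U(x,y)$, where
\[
\cH_0=-\dv_yA\nabla_y,\qquad \cH_1=-h(\dv_xA\nabla_y+\dv_yA\nabla_x)+v,\qquad \cH_2=-h^2\dv_xA\nabla_x+h^4q.
\]
We write $a(\zeta):=A(x)\zeta\cdot\zeta$. The mean in $y$ is $\langle\cdot\rangle$, and $v_\nu(x)$, $\nu\in\Z^d$, are the Fourier coefficients of $v$. On functions of mean zero, $\cH_0^{-1}$ divides the coefficient of index $\nu$ by $a(\nu)$, and $|a(\nu)|\ge3|\nu|^2/4$ on the strip.

Here constants depend only on $d,r,C_0$. A function of $(x,y)$ is $O(b)$ if it is holomorphic in $x$ on a strip of width $1/C$, with values in the algebra $\mH^{d+3}(\T^d)$ and norm at most $Cb$. An operator $\sum_\alpha c_\alpha(h\partial_x)^\alpha$ is $O(b)$ if its coefficients are. It has \emph{weight} $j$ if its order is at most $j$ and $c_\alpha=O(h^{j-|\alpha|})$. Its \emph{symbol} is $\sum_\alpha c_\alpha(i\zeta)^\alpha$. By the Cauchy estimates, differentiation in $x$ preserves these bounds on a narrower strip; it will be used a bounded number of times. Weights add under composition. We assume that $v=O(\sigma)$.\\

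\noindent$\star$ We seek formal series $S(t)=\sum_{j\ge0}t^jS_j$ and $P(t)=\sum_{j\ge1}t^jP_j$ of differential operators in $x$ such that
\begin{equation}\label{formal}
(\cH_0+t\cH_1+t^2\cH_2)S(t)=S(t)P(t),\qquad S(t)^*S(t)=\mathrm{Id}.
\end{equation}
The $S_j$ send functions of $x$ to functions of $(x,y)$, and their formal adjoints include the mean in $y$. The $P_j$ act on functions of $x$. Let $S_0u:=u$, $S_{-1}:=0$ and, for $j\ge1$,
\begin{equation}\label{recursion}
\begin{array}{c}
\displaystyle F_j:=\cH_1S_{j-1}+\cH_2S_{j-2}-\sum_{i=1}^{j-1}S_{j-i}P_i,\qquad P_j:=\langle F_j\rangle,\\[12pt]
\displaystyle S_j:=-\cH_0^{-1}(F_j-\langle F_j\rangle)-\frac12\sum_{i=1}^{j-1}S_i^*S_{j-i}.
\end{array}
\end{equation}
The last sum is symmetric and independent of $y$, so both identities in (\ref{formal}) hold. They give $P(t)=S(t)^*(\cH_0+t\cH_1+t^2\cH_2)S(t)$. Hence each $P_j$ is symmetric, with real coefficients. By induction, $S_j$ and $P_j$ have weight $j$; the derivative in $y$ lost by $\cH_1$ is restored by $\cH_0^{-1}$. We define the \emph{effective operator}
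\[
P[A,v]:=P_1+\dots+P_N.
\]

\noindent$\star$ Next we examine its dependence on $v$. The recursion is polynomial in $v$, so $P[A,v]=\sum_{k=0}^NP^{(k)}(v,\dots,v)$ with $P^{(k)}$ symmetric and $k$-linear. If $v_i=O(b_i)$, then $P^{(k)}(v_1,\dots,v_k)=O(b_1\cdots b_k)$. A change of $A$ by $O(b)$ changes this operator by $O(bb_1\cdots b_k)$. By induction, a term of degree $k$ in $S_j$ or $P_j$ has order at most $j-k$.

If $v$ does not depend on $y$, then (\ref{recursion}) gives $S_j=0$ for $j\ge1$ and $P[A,v]=\cH_2+v$. Moreover, $P[A,v]$ is unchanged when $v$ is translated in $y$. Averaging over these translations, we find
\begin{equation}\label{lowterms}
P^{(0)}=\cH_2,\qquad P^{(1)}(v)=\langle v\rangle.
\end{equation}
In particular, $P[A,v]$ has order at most $N-2=2J$.\\

\noindent$\star$ Finally we compute the quadratic term. Up to terms carrying an extra factor $h$, symbols multiply under composition. To this accuracy, (\ref{formal}) is the perturbation series of the simple eigenvalue near zero of $a(-i\nabla_y+t\zeta)+tv(x,\cdot)$ on $\T^d$, with $x$ frozen. By the second order perturbation formula, the part of this eigenvalue which is quadratic in $v$ is
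\[
-t^2\sum_{\nu\ne0}\frac{v_\nu v_{-\nu}}{a(\nu)+2tA\nu\cdot\zeta}.
\]
We expand to order $t^N$ and put $t=1$. Odd powers cancel between $\nu$ and $-\nu$. After polarization, for $v=O(b)$ and $v'=O(b')$, the symbol of $P^{(2)}(v,v')$ is
\begin{equation}\label{quadratic}
-\sum_{\nu\ne0}v_\nu v'_{-\nu}\,e_\nu(\zeta)+O(hbb'),\qquad\mbox{where }\ e_\nu(\zeta):=\sum_{j=0}^J\frac{(2A\nu\cdot\zeta)^{2j}}{a(\nu)^{2j+1}}.
\end{equation}

\section{Perturbation of the amplitudes of the oscillations}\label{secTune}

We now change $A$ slightly and adjust $v$ so that the effective operator stays almost the same. Let $\mathscr P$ be the space of real even polynomials in $\zeta\in\R^d$ of degree at most $2J$. Set
\[
\mathscr N:=\{1,\dots,4J+1\}^d,\qquad\beta_r(y):=\sum_{\nu\in\mathscr N}2\cos(\nu\cdot y).
\]

\begin{lemma}\label{lemOnto}
For each real positive definite matrix $A$, the map $\Lambda_A:c\mapsto-4\sum_{\nu\in\mathscr N}c_\nu e_\nu$ sends $\R^{\mathscr N}$ onto $\mathscr P$.
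\end{lemma}
\begin{proof}
Let $\ell$ be a linear form on $\mathscr P$ which vanishes on the $e_\nu$. Define the polynomial $\pi(\eta):=\sum_{j=0}^J\ell\big((2A\eta\cdot\zeta)^{2j}\big)$. Then $\ell(e_\nu)=a(\nu)^{-1}\pi(\nu/a(\nu))$. The function $\nu\mapsto a(\nu)^{2J}\pi(\nu/a(\nu))$ is a polynomial of degree at most $4J$ which vanishes on $\mathscr N$, so it is zero. Since $\nu\mapsto\nu/a(\nu)$ is a bijection of $\R^d\setminus\{0\}$, all homogeneous parts of $\pi$ vanish. Powers of linear forms span the homogeneous polynomials, hence $\ell=0$.
\end{proof}

By compactness, the right inverse $\Lambda_A^+:=\Lambda_A^\top(\Lambda_A\Lambda_A^\top)^{-1}$ is holomorphic and bounded in a complex neighbourhood of the real symmetric matrices with $|A-I|\le1/4$.

Let $A'$ satisfy the same assumptions as $A$, with $A'-A=O(\sigma^2h)$. Take $v=\sigma\beta_r+\vartheta$, where $\vartheta=\vartheta(y)=O(\sigma h)$ is real. For real functions $c=(c_\nu(x))_{\nu\in\mathscr N}$, define
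\[
w_c(x,y):=\sigma\sum_{\nu\in\mathscr N}2c_\nu(x)\cos(\nu\cdot y),\qquad R(c):=\sigma^{-2}\big(P[A',v+w_c]-P[A,v]\big).
\]
Section \ref{secExp} gives $R(0)=O(h)$. Suppose that $c=O(h)$ and $c'=O(h^i)$ with $i\ge1$. Since $\langle w_{c'}\rangle=0$ and $\sigma\le h$, we get from (\ref{lowterms})
\[
R(c+c')-R(c)=2\sigma^{-2}P^{(2)}(\sigma\beta_r,w_{c'})+O(h^{i+1}),
\]
with $P^{(2)}$ computed for $A'$. By (\ref{quadratic}), the symbol of this operator is $\Lambda_{A'}c'+O(h^{i+1})$.

Assume that $R(c)=O(h^i)$. This operator is real and symmetric. Comparing it with its transpose shows that its coefficients of odd order are $O(h^{i+1})$. Let $p$ be the even part of its symbol and take $c':=-\Lambda_{A'}^+p$. Then $c'=O(h^i)$ and $R(c+c')=O(h^{i+1})$. Starting from $c=0$, we reach in $N$ steps a real $c=O(h)$ such that
\begin{equation}\label{match}
P[A',v+w_c]-P[A,v]=O(h^{N+1}).
\end{equation}
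All these operations preserve the periods in $x$. In the original variable, set $W(x):=K^2w_c(x/h,Kx)$. For large $K$ we have $\|W\|_{1/K}\le CK^2\sigma h\le K^2\sigma$. The appendix turns (\ref{match}) into an estimate for the true operators. This gives the following statement, written in the original variable.

\begin{proposition}\label{propHide}
Given $d,r,C_0$, the following holds for all sufficiently large integers $K$, with $h=K^{-1/2}$ and any $\sigma\in(0,h^4]$. Let $A,A',q\in\mathscr A_h$ be $L$-periodic for an integer $L$, with $A,A'$ symmetric, and let $\vartheta$ be a real function on $\T^d$. Assume that
\[
\|A-I\|_h,\ \|A'-I\|_h\le\tfrac14,\qquad\|A'-A\|_h\le\sigma^2h,\qquad\|q\|_h\le C_0,\qquad\|\vartheta\|_{\mH^{d+3}(\T^d)}\le\sigma h.
\]
Set $B(x):=K^2(\sigma\beta_r+\vartheta)(Kx)$. Then there is an $L$-periodic $W\in\mathscr A_{1/K}$, with $\|W\|_{1/K}\le K^2\sigma$, such that $H(A,q+B)$ and $H(A',q+B+W)$ are $(K^{-1/4},K^r)$-close.
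\end{proposition}

\begin{remark}
For $v'=v$, the leading term of (\ref{quadratic}) has a fixed sign. To correct in both directions, we modulate an oscillation which is already there. This is why all the oscillations are placed in the medium from the start.
\end{remark}

\section{Construction of the random potential}\label{secConstr}

\subsection{Scales and displacements}

Let $K_0$ be a large power of two and $K_n:=K_{n-1}^2$. We also use integers $m_n$. Below, we require a finite number of times that $K_n$ exceed a threshold depending only on $d$, $V_0$ and $m_n$. Call the largest threshold $K_\star(m_n)$. We start from $m_1:=2d+20$ and $K_1\ge K_\star(m_1)$. We put $m_{n+1}:=m_n+1$ if $K_{n+1}\ge K_\star(m_n+1)$, and $m_{n+1}:=m_n$ otherwise. Then all the requirements are met and $m_n\to\infty$.

For $n\ge1$, choose a prime $p_n\in[K_n^{5m_n},2K_n^{5m_n}]$ and set
\[
\ell_n:=K_n^{4m_n+4},\qquad L_n:=\ell_np_1\cdots p_n,\qquad r_n:=54\,d\,m_n,\qquad T_n:=K_n^{r_n}.
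\]
Put also $L_0:=1$ and $T_0:=K_0^3$. The primes $p_n$ are odd and distinct, and $L_{n-1}$ divides $L_n$. Since $K_1\cdots K_n\le K_n^2$, we have $L_n\le K_n^{17m_n}$. Therefore
\begin{equation}\label{scales}
L_n^d\,T_n^{-1/3}\le K_n^{-1}\quad(n\ge0),\qquad K_{n+1}\ell_{n+1}\le K_n^{8m_n+18}\le K_n^{-1}\ell_np_n\quad(n\ge1).
\end{equation}
The displacements of generation $n$ take their values in the grid $Z_n:=m_n^{-1}\Z^d\cap[-m_n,m_n]^d$.

\begin{lemma}\label{lemXi}
If $K_n$ is large enough, there is a map $\xi_n:(\Z/p_n\Z)^d\to Z_n$ with the following property. Let $a_1,\dots,a_M$ be distinct, with $M\le m_n$, and let $j$ be uniformly distributed in $(\Z/p_n\Z)^d$. Then the law of $(\xi_n(a_i+j))_{i\le M}$ is within $1/m_n$, in total variation, of the uniform law on $Z_n^M$.
\end{lemma}
\begin{proof}
Choose the values of $\xi_n$ independently and uniformly. The frequency of a given pattern has expectation $|Z_n|^{-M}$. It changes by at most $Mp_n^{-d}$ when one value is modified. By the bounded differences inequality \cite{McD}, it deviates from its expectation by more than $\delta$ with probability at most $2\exp(-2\delta^2p_n^d/M^2)$. For fixed $m_n$, the number of patterns and of choices of the $a_i$ is polynomial in $p_n$. A union bound concludes the proof.
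\end{proof}

The \emph{grains} of generation $n$ are the cubes $2\pi\ell_n(a+[0,1)^d)$, $a\in\Z^d$. Consider the function equal to $\xi_n(a)$ on the grain of index $a$, and let $U_n$ be its convolution with the centred Gaussian density of covariance $\ell_nI$. This field is entire and $\ell_np_n$-periodic. With constants depending only on $d$,
\begin{equation}\label{Ubounds}
\sup_{\R^d}|U_n|\le Cm_n,\qquad\|DU_n\|_1\le Cm_nK_n^{-2m_n-2},\qquad|U_n(X)-\xi_n(a)|\le Cm_ne^{-c\sqrt{\ell_n}}.
\end{equation}
The last estimate holds for $X$ in the grain $a$, at distance at least $\ell_n^{3/4}/2$ from its boundary. Define $A_0:=I$ and
\[
A_n:=\Big(I+\sum_{j\le n}DU_j\Big)^{-1}\Big(I+\sum_{j\le n}DU_j\Big)^{-\top}.
\]
With suitable thresholds, $\|A_n-A_{n-1}\|_1\le K_n^{-2m_n-1}$ and $\|A_n-I\|_1\le1/4$.

\subsection{A chain of periodic operators}

Set $\sigma_n:=K_n^{-m_n}$ and $B_n(X):=K_n^2\sigma_n\beta_{r_n}(K_nX)$. We require that the norms of $\beta_{r_n}$ in $\mathscr A_1$ and in $\mH^{d+3}(\T^d)$ be at most $K_n$. We shall define
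\begin{equation}\label{chain}
H_{-1}:=-\Delta+V_0,\qquad H_n:=H(A_n,q_n),\qquad q_n:=V_0+\sum_{j\ge1}B_j+\sum_{j=1}^nW_j\quad(n\ge0),
\end{equation}
where $W_j$ is $L_j$-periodic and $\|W_j\|_{1/K_j}\le K_j^{2-m_j}$. Note that all the $B_j$ are $1$-periodic, so $H_n$ is $L_n$-periodic.

Suppose that $W_1,\dots,W_{n-1}$ are known. We obtain $W_n$ from Proposition \ref{propHide}, applied with $K=K_n$, $h=1/K_{n-1}$, $r=r_n$, $\sigma=\sigma_n$, $A=A_{n-1}$, $A'=A_n$ and
\[
q=V_0+\sum_{j<n}(B_j+W_j),\qquad\vartheta(y)=K_n^{-2}\sum_{j>n}B_j(y/K_n).
\]
Let us check the remaining assumptions. We have $\|q\|_h\le C_0:=\|V_0\|_1+1$. The function $\vartheta$ is defined on $\T^d$ because $K_n$ divides $K_j$. Since $m_n\ge2d+20$,
\[
\|\vartheta\|_{\mH^{d+3}(\T^d)}\le\sum_{j>n}K_j^{d+6-m_j}\le2K_n^{2d+12-2m_n}\le\sigma_nh .
\]
Finally, $H_0-H_{-1}$ is a potential bounded by $K_0^{-30}$, so $\|\varphi(H_0)-\varphi(H_{-1})\|\le K_0^{-30}[\varphi]$. We conclude that
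\begin{equation}\label{closeChain}
H_{n-1}\mbox{ and }H_n\mbox{ are }(K_n^{-1/4},T_n)\mbox{-close for every }n\ge0.
\end{equation}

\subsection{Return to the physical coordinates}

Let $\Om$ be the projective limit of the tori $\R^d/2\pi L_n\Z^d$. It is a compact abelian group, with Haar probability measure $d\om$, on which $\R^d$ acts by $\om\mapsto\om+X$. Continuous $L_n$-periodic functions define continuous functions on $\Om$, and these are dense in $\mathscr C(\Om)$. Because $m_n\to\infty$, the Cauchy estimates show that $A_n$, $q_n$ and $\sum_{j\le n}DU_j$ converge uniformly with all their derivatives. From now on, $A$ and $q$ denote the first two limits, and $\mathscr J:=\det(I+\sum_jDU_j)$. Set
\[
\Phi_\om(X):=X+\sum_{n\ge1}\big(U_n(\om+X)-U_n(\om)\big),\qquad\tau_x\om:=\om+\Phi_\om^{-1}(x).
\]
For large $K_0$, we have $1/2\le\mathscr J\le2$, and $\Phi_\om$ is a diffeomorphism which is $2$-Lipschitz together with its inverse. Each $U_n$ is bounded and $\sum\|DU_n\|_\infty<\infty$. Hence
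\begin{equation}\label{sublinear}
\Phi_\om(X)=X+o(|X|)\quad\mbox{as }|X|\to\infty,\mbox{ uniformly in }\om.
\end{equation}
The identity $\Phi_\om(X+X')=\Phi_\om(X)+\Phi_{\om+X}(X')$ shows that $\tau$ is a continuous action. For $F\in\mathscr C(\Om)$, a change of variables and (\ref{sublinear}) give, as $R\to\infty$,
\[
\avg_{|x|<R}F(\tau_x\om)=\avg_{|X|<R}(F\mathscr J)(\om+X)+o(1)\longrightarrow\int_\Om F\mathscr J\,d\om ,
\]
uniformly in $\om$, where $\avg$ denotes the average. Thus $\tau$ is uniquely ergodic, with invariant probability measure $d\PP=\mathscr J\,d\om$. We define
\[
\mathcal V:=q-\mathscr J^{-1/2}\dv\big(A\nabla\mathscr J^{1/2}\big).
\]
The map $(\mathcal U_\om u)(X):=\mathscr J(\om+X)^{1/2}u(\Phi_\om(X))$ is unitary. It transforms $-\Delta$ into
\[
w\mapsto-\mathscr J^{-1/2}\dv\big(\mathscr JA\nabla(\mathscr J^{-1/2}w)\big)=-\dv(A\nabla w)+\mathscr J^{-1/2}\dv(A\nabla\mathscr J^{1/2})\,w,
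\]
the coefficients being evaluated at $\om+X$. Consequently
\begin{equation}\label{conj}
\mathcal U_\om H_\om\,\mathcal U_\om^{-1}=H\big(A(\om+\cdot),q(\om+\cdot)\big).
\end{equation}
As $K_0\to\infty$, both $\mathcal V-V_0$ and $D\Phi_\om-I$ tend to zero uniformly. This proves (P2) for large $K_0$.

\section{Loss of correlations}\label{secMix}

\begin{proposition}\label{propMix}
The action $\tau$ is mixing of all orders.
\end{proposition}
\begin{proof}
We prove (\ref{defMix}) by induction on $M$, the case $M=1$ being the invariance of $\PP$. By multilinearity and the induction hypothesis, we may assume that the $G_i$ are real, bounded by one and of mean zero. We may also take $x_1=0$. Call $\mathcal I$ the integral on the left of (\ref{defMix}), and define $n$ by
\[
K_n\ell_n\le\max_i|x_i|<K_{n+1}\ell_{n+1}.
\]
Then $n\to\infty$ as the points separate. We write $m,\xi$ for $m_n,\xi_n$.\\

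\noindent$\star$ We first resample generation $n$ without affecting the others. For $j\in(\Z/p_n\Z)^d$, the Chinese remainder theorem provides $\gamma_j\in\Om$ which equals $2\pi\ell_nj$ modulo $2\pi\ell_np_n\Z^d$ and vanishes modulo $2\pi(L_{n'}/p_n)\Z^d$ for all $n'\ge n$. Translation by $\gamma_j$ fixes every $U_{n'}$ with $n'\ne n$ and replaces $\xi$ by $\xi(\cdot+j)$. It is trivial modulo $2\pi L_{n-1}\Z^d$, so $\gamma_j\to0$ in $\Om$, uniformly in $j$.

Let $X_i:=\Phi_\om^{-1}(x_i)$. Call $\om$ \emph{regular} if all the points $\om+X_i=\tau_{x_i}\om$ are at distance at least $\ell_n^{3/4}$ from the boundaries of the grains of generation $n$. Since $\tau$ preserves $\PP\le2\,d\om$, the other $\om$ have probability $O(\ell_n^{-1/4})$.

Fix a regular $\om$ and a representative of it in $\R^d$ modulo $2\pi L_n\Z^d$. Let $a_i$ be the index of the grain containing $\om+X_i$. The $a_i$ are not all equal, by the choice of $n$. Those which differ remain distinct modulo $p_n$, by (\ref{scales}).

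Set $X_i^j:=\Phi_{\om+\gamma_j}^{-1}(x_i)$. Since $|\Phi_{\om+\gamma_j}-\Phi_\om|\le Cm$, we have $|X_i^j-X_i|\le Cm$. So $\om+X_i^j$ is still deep inside the grain $a_i$, and (\ref{Ubounds}) yields
\[
\Phi_\om(X_i^j)=x_i-z_i^j+o(1),\qquad z_i^j:=\xi(a_i+j)-\xi(a_i)-\xi(a_1+j)+\xi(a_1).
\]
As $\tau_{x_i}(\om+\gamma_j)=\om+X_i^j+\gamma_j$, uniform continuity gives $G_i(\tau_{x_i}(\om+\gamma_j))=G_i(\tau_{x_i-z_i^j}\om)+o(1)$. Likewise $\mathscr J(\om+\gamma_j)=\mathscr J(\om)+o(1)$. The invariance of the Haar measure then leads to
\begin{equation}\label{resampled}
\mathcal I=\int_{\{\om\ \mathrm{regular}\}}\avg_j\prod_{i=1}^MG_i(\tau_{x_i-z_i^j}\om)\,d\PP+o(1).
\end{equation}

\noindent$\star$ We now average over the displacement of one grain. Choose $a\ne a_1$ among the $a_i$. Set $\mathcal C:=\{i\,|\,a_i=a\}$ and $F_{\mathcal C}:=\prod_{i\in\mathcal C}G_i\circ\tau_{x_i}$. By Lemma \ref{lemXi}, with an error $o(1)$, we may replace the values $\xi(a_i+j)$ in (\ref{resampled}) by independent uniform variables in $Z_n$, one for each grain. Only the factors with $i\in\mathcal C$ depend on the variable of the grain $a$. Hence the modulus of the average in (\ref{resampled}) is at most
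\begin{equation}\label{onegrain}
\sup_{z_0\in[-3m,3m]^d}\Big|\avg_{z\in Z_n}F_{\mathcal C}(\tau_{z_0-z}\om)\Big|+o(1).
\end{equation}
The function $z\mapsto F_{\mathcal C}(\tau_z\om)$ has a modulus of continuity independent of $\om$ and of the $x_i$. So we may replace $Z_n$ by $[-m,m]^d$. For fixed $R$, we may then replace $F_{\mathcal C}$ by $F_{\mathcal C,R}:=\avg_{u\in[0,R]^d}F_{\mathcal C}\circ\tau_u$, at the cost $O(R/m)$. Thus (\ref{onegrain}) is at most $4^d\avg_{z\in[-4m,4m]^d}|F_{\mathcal C,R}(\tau_z\om)|+o(1)$. Integrating, we obtain
\[
|\mathcal I|\le4^d\sum_{\mathcal C}\|F_{\mathcal C,R}\|_{\mL^2(\PP)}+o(1),
\]
where the sum runs over the nonempty proper subsets of $\{1,\dots,M\}$.\\

\noindent$\star$ If $\mathcal C$ has one element, the norm does not depend on the $x_i$, and it tends to zero as $R\to\infty$ by ergodicity. This settles the case $M=2$. Otherwise, the induction hypothesis and dominated convergence give, as the points separate,
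\[
\|F_{\mathcal C,R}\|^2_{\mL^2(\PP)}\longrightarrow\avg_{u,u'\in[0,R]^d}\ \prod_{i\in\mathcal C}\int_\Om G_i\cdot(G_i\circ\tau_{u-u'})\,d\PP .
\]
By the case $M=2$, the right hand side tends to zero as $R\to\infty$. Therefore $\mathcal I\to0$.
\end{proof}

\section{Persistence of ballistic extended states}\label{secAC}

\subsection{Quantitative estimates for one periodic operator}

In this paragraph, $H=H(A,q)$ is any operator with $I/2\le A\le2I$ and $\|A\|_{\mathscr C^2}+\|q\|_\infty\le C_1$. We fix $f\in\Cc(\R^d)$ and a real $\chi\in\Cc(\R)$, and set $g:=\chi(H)f$. Constants depend only on $d$, $C_1$, $\chi$, $\|f\|_{\mH^1}$ and the radius of a centred ball containing $\supp f$.

The group $e^{itH}$ is uniformly bounded on $\mH^1$ and $\mH^2$. The velocity $Y:=i[H,x_1]=-i(Ae_1\cdot\nabla+\dv(Ae_1\,\cdot))$ maps $\mH^1$ to $\mL^2$ and $\mH^2$ to $\mH^1$. For $u\in\mH^1$ with $x_1u\in\mL^2$, the Heisenberg equation, justified by truncating $x_1$, reads
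\begin{equation}\label{heis}
e^{itH}x_1e^{-itH}u=x_1u+tQ^tu,\qquad Q^t:=\frac1t\int_0^te^{isH}Ye^{-isH}ds,\qquad\|Q^tu\|\le C\|u\|_{\mH^1}.
\end{equation}
The same holds for the other coordinates.

Assume now that $H$ is $L$-periodic, with $L\ge1$. It is the direct integral of the operators $H(k)=(-i\nabla+k)\cdot A(-i\nabla+k)+q$ on the periodicity cell, for $k\in[0,1/L)^d$ with normalized measure. The fibres of $Y$ are $Y(k)=\partial_{k_1}H(k)$. Let $\lambda_1(k)\le\lambda_2(k)\le\cdots$ be the eigenvalues, $\Pi_\lambda(k)$ the eigenprojections, and $Y_{\beta\alpha}(k)$ the matrix of $Y(k)$ in an orthonormal eigenbasis. As in \cite{AsKn}, the asymptotic velocity $Q$ has fibres $\sum_\lambda\Pi_\lambda Y\Pi_\lambda$. It commutes with $H$. We denote by $\mu$ the spectral measure of the vector $Qg$, which is supported in $\supp\chi$. Finally, let $\rho\in\Cc(-1,1)$ be an even probability density and $\rho_T:=T\rho(T\cdot)$.

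\begin{lemma}\label{lemPer}
For $T\ge1$,
\begin{equation}\label{perEst}
\|Q^Tg-Qg\|\le CL^dT^{-1/2},\qquad\|\mu-\mu*\rho_T\|_{\rm TV}\le CL^dT^{-1/3}.
\end{equation}
In particular, $\|Qg\|_{\mH^2}\le C$ and $\mu$ is absolutely continuous.
\end{lemma}
\begin{proof}
$\star$ We begin with a sum rule. The function $s_j:=\lambda_1+\dots+\lambda_j$ is the minimum of $\operatorname{Tr}(\Pi H(k))$ over orthogonal projections of rank $j$ with range in the form domain. Each trace is quadratic in $k_1$, with second derivative at most $4j$. So $\partial_{k_1}^2s_j$ is a measure bounded above by $4j\,dk_1$. Its integral over a period is zero. On the open set where $\lambda_j<\lambda_{j+1}$, second order perturbation theory gives
\[
\partial_{k_1}^2s_j\le4j-2\,\Theta_j,\qquad\Theta_j:=\sum_{\alpha\le j<\beta}\frac{|Y_{\beta\alpha}|^2}{\lambda_\beta-\lambda_\alpha}.
\]
It follows that $\avg_k\big(1_{\{\lambda_j<\lambda_{j+1}\}}\Theta_j\big)\le2j$. By comparison with the Laplacian, at most $CL^d$ eigenvalues are smaller than or equal to $\max\supp\chi$. A pair with $\lambda_\alpha<\lambda_\beta$ appears in $\Theta_j$, where $j$ is the last index such that $\lambda_j=\lambda_\alpha$. Summing over $j\le CL^d$, we get
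\begin{equation}\label{sumrule}
\avg_k\sum_{\lambda_\alpha\in\supp\chi}\ \sum_{\lambda_\beta\ne\lambda_\alpha}\frac{|Y_{\beta\alpha}|^2}{|\lambda_\beta-\lambda_\alpha|}\le CL^{2d}.
\end{equation}
Let $\mathcal K$ have fibre matrices $\kappa(\lambda_\beta,\lambda_\alpha)Y_{\beta\alpha}$, where $\kappa$ vanishes on the diagonal and $|\kappa(\lambda,\lambda')|\le2\min(1,(T|\lambda-\lambda'|)^{-1})$. Then $|\kappa|^2\le4(T|\lambda-\lambda'|)^{-1}$. The fibres of $g$ have norm at most $C$, because $\supp f$ meets a bounded number of cells. Using Hilbert--Schmidt norms and (\ref{sumrule}), we obtain
\begin{equation}\label{offdiag}
\|\mathcal Kg\|\le CL^dT^{-1/2}.
\end{equation}
The operator $Q^T-Q$ has this form, with $\kappa=(e^{iT(\lambda-\lambda')}-1)/(iT(\lambda-\lambda'))$ off the diagonal. This proves the first estimate. Letting $T\to\infty$ gives $\|Qg\|\le C$, hence $\|Qg\|_{\mH^2}\le C$.\\

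\noindent$\star$ Next we show that
\begin{equation}\label{moment}
\|x_1Q^\theta g\|\le C\theta\qquad\mbox{for }\theta\ge1.
\end{equation}
Let $0\le s\le\theta$ and $w:=e^{-isH}g$. Write $\chi(H)$ and $H\chi(H)$ as Fourier integrals. By (\ref{heis}), $\|x_1w\|+\|x_1Hw\|\le C\theta$. Since $H(x_1w)=x_1Hw-iYw$, elliptic regularity gives $\|x_1w\|_{\mH^2}\le C\theta$, and so $\|x_1Yw\|\le C\theta$. Moreover $\|Yw\|_{\mH^1}\le C$. A second use of (\ref{heis}) yields $\|x_1e^{isH}Yw\|\le C\theta$, which implies (\ref{moment}).\\

\noindent$\star$ Let $\varphi\in\Cc(\R)$ with $|\varphi|\le1$, and put $\psi:=\varphi-\varphi*\rho_T$. The primitive $\Psi(E):=\int\rho_T(s)\big(\int_{E-s}^E\varphi\big)\,ds$ of $\psi$ belongs to $\Cc(\R)$ and satisfies $|\Psi|\le1/T$, $|\Psi'|\le2$. By (\ref{heis}), $i[e^{itH},x_1]=itQ^te^{itH}$. Integrating against $\hat\Psi$, we find that $i[\Psi(H),x_1]$ has fibre matrices
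\[
\frac{\Psi(\lambda_\beta)-\Psi(\lambda_\alpha)}{\lambda_\beta-\lambda_\alpha}\,Y_{\beta\alpha},
\]
the quotient being $\psi(\lambda_\alpha)$ when the eigenvalues coincide. So (\ref{offdiag}) applies to $i[\Psi(H),x_1]-\psi(H)Q$. For $1\le\theta\le T$, we deduce
\[
\Big|\int\psi\,d\mu\Big|=|(Qg,\psi(H)Qg)|\le|(Q^\theta g,[\Psi(H),x_1]g)|+CL^d\theta^{-1/2}.
\]
By (\ref{moment}), the first term on the right is at most
\[
\|\Psi\|_\infty\big(\|Q^\theta g\|\,\|x_1g\|+\|x_1Q^\theta g\|\,\|g\|\big)\le C\theta/T.
\]
The choice $\theta=T^{2/3}$ proves the second estimate.
\end{proof}

\subsection{Passage to the limit}

Fix $\om\in\Om$. We translate the coefficients of the operators (\ref{chain}) by $\om$ and keep the notation $H_n$. On each pair $(H_{n-1},H_n)$ this is an ordinary translation, so (\ref{closeChain}) still holds. The $H_n$ converge in the norm resolvent sense to the operator $H$ in (\ref{conj}). All these operators satisfy the bounds of the previous paragraph with a constant $C_1$ independent of $n$, $\om$ and $K_0$. We write $g_n,Y_n,Q_n^t,Q_n,\mu_n$ for the objects attached to $H_n$, and $g,Q^t$ for those attached to $H$.

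\begin{proposition}\label{propLimit}
For every $u\in\mH^1(\R^d)$, the limit $Qu:=\lim_{t\to+\infty}Q^tu$ exists in $\mL^2$. The spectral measure $\mu$ of $Qg$ for $H$ is absolutely continuous, and
\begin{equation}\label{TVfinal}
\|\mu-\mu_{-1}\|_{\rm TV}\le CK_0^{-1/8},
\end{equation}
with $C$ independent of $\om$ and $K_0$.
\end{proposition}
\begin{proof}
Set $\delta_n:=K_n^{-1/8}$.\\

\noindent$\star$ We first compare the velocities. Let $n\ge0$, $0\le s\le T_n$ and $w_n:=e^{-isH_n}g_n$. The function $\varphi(E)=e^{-isE}\chi(E)$ satisfies $[\varphi]\le CT_n$. So (\ref{closeChain}), applied to $f$, gives $\|w_n-w_{n-1}\|\le C\delta_n^2$. Both vectors are bounded in $\mH^2$, and interpolation yields $\|w_n-w_{n-1}\|_{\mH^1}\le C\delta_n$. As $\|A_n-A_{n-1}\|_{\mathscr C^1}\le C\delta_n$, we get $\|Y_nw_n-Y_{n-1}w_{n-1}\|\le C\delta_n$. Now apply (\ref{closeChain}) with $\varphi(E)=e^{isE}$ to the vector $Y_{n-1}w_{n-1}$, which is bounded in $\mH^1$. After averaging in $s$,
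\begin{equation}\label{Qt}
\|Q_n^tg_n-Q_{n-1}^tg_{n-1}\|\le C\delta_n\qquad\mbox{for }0<t\le T_n.
\end{equation}
Both operators are $L_n$-periodic. Taking $t=T_n$ and using (\ref{perEst}) and (\ref{scales}), we obtain
\begin{equation}\label{Qn}
\|Q_ng_n-Q_{n-1}g_{n-1}\|\le C\delta_n .
\end{equation}
Thus $Q_ng_n$ has a limit $g_\star$. For fixed $t$, we have $Q_n^tg_n\to Q^tg$, by norm resolvent convergence and the same interpolation. For $t\in[T_n,T_{n+1}]$, estimates (\ref{Qt}) and (\ref{perEst}) then give
\[
\|Q^tg-Q_ng_n\|\le C\sum_{j>n}\delta_j+CL_n^dT_n^{-1/2}.
\]
Hence $Q^tg\to g_\star$. As $\chi$ and $f$ vary, the vectors $\chi(H)f$ are dense in $\mH^1$. By the bound in (\ref{heis}), $Q^tu$ converges for every $u\in\mH^1$.\\

\noindent$\star$ We now compare the spectral measures. Let $\varphi$ be smooth, bounded by one and supported in a fixed bounded neighbourhood of $\supp\chi+[-1,1]$. Then $[\varphi*\rho_{T_n}]\le CT_n^2$. Applying (\ref{closeChain}) to $Q_{n-1}g_{n-1}$ and using (\ref{Qn}), we find
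\[
\Big|\int\varphi*\rho_{T_n}\,d(\mu_n-\mu_{n-1})\Big|\le C\delta_n .
\]
This means that $\|(\mu_n-\mu_{n-1})*\rho_{T_n}\|_{\rm TV}\le C\delta_n$. By (\ref{perEst}) and (\ref{scales}), the convolution can be removed:
\[
\|\mu_n-\mu_{n-1}\|_{\rm TV}\le C\delta_n .
\]
So the absolutely continuous measures $\mu_n$ converge in total variation. They also converge weakly to $\mu$, because $Q_ng_n\to Qg$ and $H_n\to H$. Therefore $\mu$ is absolutely continuous, and summing over $n\ge0$ gives (\ref{TVfinal}).
\end{proof}

It remains to use the properties of the initial crystal. We rely on the theorem of Thomas \cite{Thom} (see the proof of \cite[Thm. XIII.100]{ReSi}): for $-\Delta+V_0$ and fixed $k_2,\dots,k_d$, none of the analytic eigenvalue branches in $k_1$ is constant. The derivatives of these branches are the eigenvalues of $Q_{-1}(k)$. Hence $Q_{-1}(k)$ is injective for almost every $k$.

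Moreover, a Borel set $S\subset\Sigma$ with $1_S(H_{-1})=0$ has measure zero. Indeed, each $\lambda_\alpha^{-1}(S)$ is then null. Consider a segment joining a minimum point of $\lambda_\alpha$ to a maximum point. By Fubini's theorem, almost every translate of it meets $\lambda_\alpha^{-1}(S)$ in a set of length zero. Since $\lambda_\alpha$ is Lipschitz, letting the translation tend to zero shows that $S$ meets the range of $\lambda_\alpha$ in a null set.

Take $\om=0$, a function $\chi$ equal to one on $\Sigma$, and a sequence $(f_i)$ of $\Cc(\R^d)$ which is dense in $\mL^2$. Let $\varrho_i$ be the density of the measure $\mu_{-1}$ associated with $f_i$. Let $S$ be the part of $\Sigma$ where all the $\varrho_i$ vanish. Then $Q_{-1}1_S(H_{-1})=0$, so $|S|=0$ by the two preceding facts. Consequently, there are $i_0$ and $c>0$ such that $\varrho_1+\dots+\varrho_{i_0}\ge c$ on $\Sigma$, outside a set of measure less than $\eps/2$. These choices do not involve $K_0$.

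For a general $\om$, the operator $H_{-1}$ is translated by a vector of $[0,2\pi)^d$. We translate $f_1,\dots,f_{i_0}$ in the same way. This leaves the $\varrho_i$ unchanged and keeps the constants uniform. By (\ref{TVfinal}), for large $K_0$, the sum of the $i_0$ measures $\mu$ has a density within $c\eps/2$ of $\varrho_1+\dots+\varrho_{i_0}$ in $\mL^1(\R)$. This density is therefore positive on $\Sigma$ outside a set of measure less than $\eps$. With (\ref{conj}), this proves (P3).

It also shows that the bounded operator $Q:\mH^1\to\mL^2$ is nonzero, so it does not vanish on $\Cc(\R^d)$. The map $\mathcal U_\om$ preserves $\Cc(\R^d)$ and turns $x_1$ into the first component of $\Phi_\om(X)$. For $w\in\Cc(\R^d)$, identity (\ref{heis}) gives $\|\,|X|e^{-itH}w\|=O(t)$. By (\ref{sublinear}), we get $\|(\Phi_\om(X)-X)e^{-itH}w\|=o(t)$. So the limit in (P4) exists and equals $\mathcal U_\om^{-1}Q\,\mathcal U_\om u$. Together with Section \ref{secConstr} and Proposition \ref{propMix}, this establishes our main result.

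\begin{proposition}\label{propMain}
Let $d\ge2$ and let $V_0$, $E_\star$, $\eps$ be as in Section \ref{secSetting}. There is a stationary random potential satisfying \emph{(P1)--(P4)}. In particular, in every dimension $d\ge2$ there is a nonconstant, bounded and smooth random potential, mixing of all orders, such that $-\Delta+V_\om$ has absolutely continuous spectrum and ballistic transport for every $\om$.
\end{proposition}

\section{Conclusion}

We have destroyed the long range order of a crystal, up to mixing of all orders, while keeping ballistic extended states at most energies of a prescribed window (Proposition \ref{propMain}). Thus mixing alone implies neither localization in the plane nor slower than ballistic motion in higher dimensions. Some questions are left open. We do not exclude a singular component in the spectrum. Our mixing is qualitative, and we claim neither a rate nor positive entropy. Finally, the compensation uses arbitrarily short wavelengths, so the corresponding problem on $\Z^d$ would need another idea.

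\section{Appendix: justification of the expansion}

We complete the proof of Proposition \ref{propHide}. We use the rescaled variable and the notation of Sections \ref{secExp}--\ref{secTune}, the dilation being normalized to be unitary. Let $\tilde H$ and $\tilde H'$ be the two operators of the proposition divided by $K$. Then $h^2\tilde H$ is (\ref{scaled}) for the data $(A,v)$, and $h^2\tilde H'$ is (\ref{scaled}) for $(A',v+w_c)$. We compare both with a single self-adjoint operator.

\subsection{Truncation of the series}

Set $P:=P[A,v]$, $S:=S_0+\dots+S_N$ and $(\mathcal Su)(x):=(Su)(x,x/h)$. By (\ref{formal}), $\cH S-SP$ is a finite sum of terms whose weights lie between $N+1$ and $2N$. Their coefficients are controlled in $\mH^{d+2}(\T^d)$, hence uniformly in $y$. The coefficients of $S$ are of class $\mathscr C^2$. We may therefore substitute $y=x/h$, and we obtain
\begin{equation}\label{trunc}
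\|\mathcal Su-u\|\le Ch\|u\|_{\mH^N},\qquad\|\tilde H\mathcal Su-\mathcal Sh^{-2}Pu\|\le Ch^{N-1}\|u\|_{\mH^{2N}}.
\end{equation}
By (\ref{match}), the same estimates hold for $\tilde H'$ and its own corrector $\mathcal S'$, with the \emph{same} operator $P$.

\subsection{A self-adjoint effective operator}

By (\ref{lowterms}) and $\sigma\le h^4$, we have $h^{-2}P=-\dv A\nabla+G$, where $G$ is a symmetric polynomial in $h\partial_x$ with coefficients $O(h^2)$. Let $\chi_0\in\Cc(\R^d)$ be real and equal to one near the origin. Put $\chi_h:=\chi_0(-ih\nabla)$ and
\[
H_{\rm e}:=-\dv A\nabla+\chi_hG\chi_h .
\]
The last term is symmetric and has norm at most $C_kh^2$ on each $\mH^k$. Hence $H_{\rm e}$ is self-adjoint and $H_{\rm e}\ge-Ch^2$. Elliptic regularity gives $\|u\|_{\mH^{k+2}}\le C_k(\|H_{\rm e}u\|_{\mH^k}+\|u\|_{\mH^k})$.

Let $\mathscr E$ be the spectral subspace of $H_{\rm e}$ for $(-\infty,2]$. It is invariant under $H_{\rm e}$, so by induction $\|u\|_{\mH^k}\le C_k\|u\|$ for all $k$ and all $u\in\mathscr E$. We have $\|(1-\chi_h)u\|_{\mH^k}\le Ch^N\|u\|_{\mH^{k+N}}$. Writing $G-\chi_hG\chi_h=(1-\chi_h)G+\chi_hG(1-\chi_h)$, we get $\|(h^{-2}P-H_{\rm e})u\|_{\mH^N}\le Ch^N\|u\|$ on $\mathscr E$. With (\ref{trunc}), this yields
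\begin{equation}\label{intertw}
\|\mathcal Su-u\|\le Ch\|u\|,\qquad\|(\tilde H\mathcal S-\mathcal SH_{\rm e})u\|\le Ch^{N-1}\|u\|\qquad\mbox{for }u\in\mathscr E.
\end{equation}

\subsection{Error estimate}

For $u\in\mathscr E$, Duhamel's formula and (\ref{intertw}) give $\|(e^{it\tilde H}\mathcal S-\mathcal Se^{itH_{\rm e}})u\|\le C|t|h^{N-1}\|u\|$. We integrate against $\hat\varphi$, and then remove $\mathcal S$ with the first estimate in (\ref{intertw}):
\[
\|(\varphi(\tilde H)-\varphi(H_{\rm e}))u\|\le C\big(h\|\varphi\|_\infty+h^{N-1}[\varphi]\big)\|u\|\qquad\mbox{for }u\in\mathscr E.
\]
The same bound holds for $\tilde H'$. If $u\in\mH^1$ is arbitrary, its component $u^\perp$ orthogonal to $\mathscr E$ satisfies, in the sense of forms,
\[
2\|u^\perp\|^2\le(u,(H_{\rm e}+Ch^2)u)\le C\big(\|\nabla u\|^2+h^2\|u\|^2\big).
\]
In the original variable, the right hand side is $Ch^2\|u\|^2_{\mH^1}$. On $u^\perp$, we simply bound $\varphi(\tilde H)-\varphi(\tilde H')$ by $2\|\varphi\|_\infty$. Finally we replace $\varphi$ by $\varphi(K\cdot)$, which multiplies $[\varphi]$ by $h^{-2}$. In the original variable, we arrive at
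\[
\big\|\big(\varphi(H(A,q+B))-\varphi(H(A',q+B+W))\big)u\big\|\le Ch\big(\|\varphi\|_\infty+h^{N-4}[\varphi]\big)\|u\|_{\mH^1}.
\]
Since $N=4r+4$, we have $h^{N-4}=K^{-2r}$. Moreover $Ch\le K^{-1/4}$ for large $K$. This is (\ref{defClose}) with $\eta=K^{-1/4}$ and $T=K^r$, as claimed in Proposition \ref{propHide}.

\begin{thebibliography}{99}\small
\bibitem{AALR} E. Abrahams, P.W. Anderson, D.C. Licciardello, T.V. Ramakrishnan. Scaling theory of localization: absence of quantum diffusion in two dimensions. \emph{Phys. Rev. Lett.} 42 (1979).
\bibitem{AsKn} J. Asch, A. Knauf. Motion in periodic potentials. \emph{Nonlinearity} 11 (1998).
\bibitem{Avil} A. Avila. On the Kotani--Last and Schr\"odinger conjectures. \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{BeGl} A. Benoit, A. Gloria. Long-time homogenization and asymptotic ballistic transport of classical waves. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).
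\bibitem{BDKMY} A. Black, D. Damanik, P. Kuchment, T. Malinovitch, G. Young. Directional ballistic transport in quantum waveguides. arXiv:2601.13471.
\bibitem{BoNa} A.-S. Bonnet-Ben Dhia, S.A. Nazarov. Obstacles in acoustic waveguides becoming ``invisible'' at given frequencies. \emph{Acoust. Phys.} 59 (2013).
\bibitem{BDL} S. Bravyi, D.P. DiVincenzo, D. Loss. Schrieffer--Wolff transformation for quantum many-body systems. \emph{Ann. Physics} 326 (2011).
\bibitem{ChNa} L. Chesnel, S.A. Nazarov. Team organization may help swarms of flies to become invisible in closed waveguides. arXiv:1510.04540.
\bibitem{DaYu} D. Damanik, P. Yuditskii. Counterexamples to the Kotani--Last conjecture for continuum Schr\"odinger operators via character-automorphic Hardy spaces. arXiv:1405.6343.
\bibitem{Faya} B. Fayad. Analytic mixing reparametrizations of irrational flows. \emph{Ergodic Theory Dynam. Systems} 22 (2002).
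\bibitem{Gao} Y. Gao. Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model. arXiv:2612.44282.
\bibitem{GKLU} A. Greenleaf, Y. Kurylev, M. Lassas, G. Uhlmann. Isotropic transformation optics: approximate acoustic and quantum cloaking. arXiv:0806.0085.
\bibitem{KLSS} Yu. Karpeshina, Y.-R. Lee, R. Shterenberg, G. Stolz. Ballistic transport for the Schr\"odinger operator with limit-periodic or quasi-periodic potential in dimension two. arXiv:1507.06523.
\bibitem{KPS} Yu. Karpeshina, L. Parnovski, R. Shterenberg. Ballistic transport for Schr\"odinger operators with quasi-periodic potentials. arXiv:2102.03677.
\bibitem{LPC} O. Leseur, R. Pierrat, R. Carminati. High-density hyperuniform materials can be transparent. \emph{Optica} 3 (2016).
\bibitem{McD} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.
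\bibitem{OA3} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, github.com/openai/math, 2026.
\bibitem{OA2} OpenAI. Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, github.com/openai/math, 2026.
\bibitem{Orns} D.S. Ornstein. On the root problem in ergodic theory. In \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, vol. II, 1972.
\bibitem{ReSi} M. Reed, B. Simon. \emph{Methods of Modern Mathematical Physics IV}. Academic Press, 1978.
\bibitem{Thom} L.E. Thomas. Time dependent approach to scattering from impurities in a crystal. \emph{Comm. Math. Phys.} 33 (1973).
\bibitem{VoYu} A. Volberg, P. Yuditskii. Kotani--Last problem and Hardy spaces on surfaces of Widom type. arXiv:1210.7069.
\end{thebibliography}

\end{document}
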